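\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[centering,margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\mathrm{wt}}
\newcommand{\ch}{\mathrm{ch}\,}
\newcommand{\charge}{\mathrm{charge}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\tr}{\mathrm{tr}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\pair}[2]{\langle #1,\alpha_{#2}^\vee\rangle}
\newcommand{\bb}{\overline{b}}

\begin{document}

\title{A charge statistic for affine Lie algebras of type $A$}
\author{Claude}
\date{Autonomous unpublished manuscript}

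\begin{abstract}
The charge of Lascoux and Sch\"utzenberger expresses the Kostka--Foulkes polynomials as generating functions for the weight spaces of $\mathfrak{sl}_n$-crystals. We extend this theorem to the affine Lie algebra $\widehat{\mathfrak{sl}}_n$, for every positive level and every pair of dominant weights. The affine charge is a sum of string lengths, one for each positive real root. It gives a positive expansion of the integrable characters in the Satake basis of the spherical Hecke algebra of a $p$-adic loop group. It also gives a positive formula for Lusztig's $t$-analogues of weight multiplicities for $\widehat{\mathfrak{gl}}_n$, and computes all $t$-string functions of type $A_{n-1}^{(1)}$ up to an explicit factor which depends only on $n$. The proof rests on a fixed point formula for Demazure crystals of level one.
\end{abstract}
\maketitle

\section{Introduction}

The \emph{Kostka--Foulkes polynomials} of a root system are the coefficients of the irreducible characters in the basis of Hall--Littlewood polynomials. They coincide with Lusztig's $t$-analogues of weight multiplicities \cite{Lus83}. In finite type $A$, Lascoux and Sch\"utzenberger \cite{LS78} showed that they count tableaux according to a statistic called \emph{charge}. The charge was later described in terms of crystals \cite{LLT95,Pat}, and identified with the \emph{energy function} on tensor products of Kirillov--Reshetikhin crystals \cite{NY97}. The \emph{quantum alcove model} of Lenart and Lubovsky \cite{LL15} computes the energy by a height statistic, and one of its purposes is to carry the charge to other root systems. Energy functions have since led to positive formulas for $t$-analogues of other finite classical types \cite{CKL,GILL}.

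The same polynomials are defined for affine root systems, where much less is known. Viswanath \cite{Vis08} related the affine $t$-analogues to Hall--Littlewood functions, and computed them for the basic representation in the simply-laced types. Type $A_1^{(1)}$ was studied in \cite{SV}. Braverman and Finkelberg \cite{BF10} conjectured that they describe the local intersection cohomology of the double affine Grassmannian. Slofstra \cite{Slo12} proved, by a cohomology vanishing theorem, that their coefficients are nonnegative. To our knowledge, no analogue of the charge has been found for any affine root system.

In this paper we construct such a statistic in type $A_{n-1}^{(1)}$. Let $B(\Lambda)$ be the crystal of an integrable highest weight module, with its action of the affine Weyl group. For $b\in B(\Lambda)$ of dominant weight, we set
\[
\charge(b):=\sum_{j=1}^{n}\ \sum_{k\ge 0}\varepsilon_{j+k}(s_{j+k-1}\cdots s_{j+1}s_j\,b)\,,
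\]
where the indices are read modulo $n$. Our main result, Theorem \ref{main}, states that
\[
K_{\Lambda\mu}(t)=\sum_{b\in B(\Lambda)_\mu}t^{\charge(b)}
\]
for all dominant weights $\Lambda$ and $\mu$ of positive level. Here $K_{\Lambda\mu}(t)$ is the coefficient of $P_\mu/P_0$ in the character of $B(\Lambda)$, where $P_\mu$ is the affine Hall--Littlewood function. The series $P_0$ is not equal to $1$ in affine type. It is the quotients $P_\mu/P_0$ which are, up to scalars, the Satake transforms of the double cosets of a $p$-adic loop group \cite{BKP16}.

The main application is therefore a positive expansion of the integrable characters in the Satake basis. We also obtain a positive formula for Lusztig's $t$-analogues for $\widehat{\mathfrak{gl}}_n$. For $\widehat{\mathfrak{sl}}_n$, Lusztig's $t$-string functions are the generating functions of the charge divided by the explicit product $P_0$. The finite type $A$ formula is a special case, and is not used in the proof.

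The proof occupies the second part of the paper. The classical arguments proceed by induction on the first letter of a tableau, and this is not available when the Dynkin diagram is a cycle. Instead, we write $K_{\Lambda\mu}(t)/(1-t)^n$ as the graded trace of an operator on a polynomial ring. The operator has a nonnegative matrix in the basis of level one Demazure characters. Each contribution to its diagonal defines a map from a Demazure crystal to itself, and a fixed point of this map singles out an element of $B(\Lambda)_\mu$.

Several ingredients have precedents. The statistic is modeled on the formulas for the finite charge as a sum over positive roots \cite{NY97,Pat}. Proposition \ref{components} is a relative of the decomposition theorem for Demazure crystals \cite{Jos03,LLM02}. Together with Proposition \ref{criterion}, it can be viewed as an affine version of Lascoux's nonsymmetric Cauchy identity \cite{Las03}, and as a crystal counterpart of the Peter--Weyl theorem for Iwahori groups \cite{FKMO}. Peter--Weyl filtrations, as well as the comparison of derivatives at $t=1$, were applied to $t$-analogues of finite type in \cite{JLZ00}. Our fixed points resemble the stationary carriers of the periodic box-ball system \cite{KTT06}.

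\section{Background}

Fix $n\ge 2$, and let $I:=\Z/n\Z$. We use the weight lattice
\[
P:=\Z\Lambda_0\oplus\Z\xi_1\oplus\cdots\oplus\Z\xi_n\oplus\Z\delta\,,
\]
and we define $\xi_j$ for all $j\in\Z$ by $\xi_{j+n}=\xi_j-\delta$. The weight $\lambda=l\Lambda_0+\sum_{j=1}^n\lambda_j\xi_j+d\delta$ has \emph{level} $l$, \emph{coordinates} $\lambda_j$, and \emph{degree} $|\lambda|:=\lambda_1+\cdots+\lambda_n$. The coordinates are indexed by $I$. The simple roots and coroots of type $A_{n-1}^{(1)}$ are given by
\[
\alpha_i:=\xi_i-\xi_{i+1}\,,\qquad \pair{\lambda}{i}:=\lambda_i-\lambda_{i+1}+l\,\delta_{i,0}\qquad(i\in I)\,.
\]
Let $Q^+:=\sum_i\Z_{\ge0}\alpha_i$, and let $\rho$ be a weight with $\pair{\rho}{i}=1$ for all $i$. The set $\Phi^+_{\rm re}$ of positive real roots consists of the distinct weights $\xi_j-\xi_l$ with $1\le j\le n$, $l>j$, and $l\not\equiv j \pmod n$. The positive imaginary roots are $m\delta$, for $m\ge1$, and they have multiplicity $n-1$. The Weyl group $W$ permutes the $\xi_j$: the simple reflection $s_i$ exchanges $\xi_j$ and $\xi_{j+1}$ for all $j\equiv i$. We write $[e^\lambda]\,g$ for the coefficient of $e^\lambda$ in a formal sum $g$.

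\subsection{Kostka--Foulkes polynomials}
Consider the series
\begin{equation}\label{defG}
\Delta:=\prod_{\alpha>0}(1-e^{\alpha})^{{\rm mult}(\alpha)}\,,\qquad
G(t):=\prod_{\alpha\in\Phi_{\rm re}^+}\frac{1}{1-te^{\alpha}}\ \prod_{m\ge1}\frac{1-t^ne^{m\delta}}{(1-te^{m\delta})^n}\,.
\end{equation}
Note that $G(1)=1/\Delta$. For dominant weights $\Lambda$ and $\mu$, the \emph{affine Kostka--Foulkes polynomial} is
\begin{equation}\label{defK}
K_{\Lambda\mu}(t):=\sum_{w\in W}(-1)^{\ell(w)}\,[e^{w(\Lambda+\rho)-\mu-\rho}]\,G(t)\,.
\end{equation}
It vanishes unless $\Lambda-\mu\in Q^+$. If the second product in $G(t)$ is replaced with $\prod_m(1-te^{m\delta})^{-(n-1)}$, then \eqref{defK} becomes \emph{Lusztig's $t$-analogue} $m_{\Lambda\mu}(t)$ for $\widehat{\mathfrak{sl}}_n$. If it is replaced with $\prod_m(1-te^{m\delta})^{-n}$, we obtain the $t$-analogue $m^{\mathfrak{gl}}_{\Lambda\mu}(t)$ for $\widehat{\mathfrak{gl}}_n$, whose imaginary roots have multiplicity $n$. In Section \ref{applications} we check that \eqref{defK} agrees with the description given in the introduction.

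\subsection{Crystals}
For $\omega$ dominant, let $B(\omega)$ be the highest weight crystal, with highest weight element $u_\omega$. Its elements of weight $\mu$ form the set $B(\omega)_\mu$. We use the standard notation $e_i$, $f_i$, $\varepsilon_i$, $\varphi_i$, $\wt$. The reflection $s_i$ acts on a crystal by reversing each $i$-string. There is a bijection $b\mapsto\bb$ from $B(\omega)$ to the lowest weight crystal $B(-\omega)$, which negates weights and exchanges $e_i$ with $f_i$. By the Weyl--Kac formula, we can rewrite \eqref{defK} as
\begin{equation}\label{ct}
K_{\Lambda\mu}(t)=[e^0]\,\bigl(F\,\Delta\,G(t)\bigr)\,,\qquad\text{where } F:=e^\mu\,\ch B(-\Lambda)\,.
\end{equation}

We follow Kashiwara's convention for tensor products, which is opposite to the one in \cite{LL15}:
\begin{equation}\label{tensor}
e_i(x\otimes y)=\begin{cases}e_ix\otimes y&\text{if }\varphi_i(x)\ge\varepsilon_i(y)\\ x\otimes e_iy&\text{otherwise}\,.\end{cases}
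\end{equation}
Thus $\varepsilon_i(x\otimes y)=\max\bigl(\varepsilon_i(x),\,\varepsilon_i(y)-\pair{\wt(x)}{i}\bigr)$.

By an \emph{$e$-graph} we mean a subset of a normal crystal which is stable under all $e_i$, regarded as a colored directed graph with a weight function. Components and isomorphisms refer to this structure. It determines $\varepsilon_i$, and hence $\varphi_i$. So \eqref{tensor} defines the tensor product of $e$-graphs, compatibly with isomorphisms. We write $u_\omega$ for the $e$-graph $\{u_\omega\}$.

For a subset $X$ of a crystal, let $F_iX:=\{f_i^kx\,:\,x\in X,\ k\ge0\}\setminus\{0\}$. A weight $\gamma$ of positive level lies in the orbit of a unique dominant weight $\omega$, and $B(\omega)$ has a unique element $u_\gamma$ of weight $\gamma$, called \emph{extremal}. The \emph{Demazure crystals} $D(\gamma)\subset B(\omega)$ are characterized by
\begin{equation}\label{demazure}
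D(\omega)=\{u_\omega\}\,,\qquad F_iD(\gamma)=\begin{cases}D(s_i\gamma)&\text{if }\pair{\gamma}{i}>0\\ D(\gamma)&\text{otherwise}\,;\end{cases}
\end{equation}
see \cite{Kas93}. They are finite $e$-graphs, in which every element can be raised to $u_\omega$. In particular, they are connected and have no nontrivial automorphisms. The character $\kappa_\gamma$ of $D(\gamma)$ is the sum of $e^\gamma$ and of terms $e^{\gamma+\beta}$ with $\beta\in Q^+\setminus\{0\}$. On these characters, $F_i$ acts as the Demazure operator.

\subsection{Multisegments}
Let $B(-\infty)$ be the crystal of the positive part of the quantum group. It has a lowest element of weight $0$, the operators $e_i$ are defined everywhere, and $\varphi_i(a)=\max\{k\,:\,f_i^ka\ne0\}$. Conjugation by Kashiwara's involution $*$ gives a second structure $e_i^*$, $f_i^*$, $\varphi_i^*$.

A \emph{segment} is a pair of integers $(j,l)$ with $j<l$, up to simultaneous translation by $n$. It \emph{starts} at $j\in I$, \emph{ends} at $l\in I$, and has \emph{length} $l-j$ and weight $\xi_j-\xi_l$. A \emph{multisegment} $a$ is a finite multiset of segments. It is \emph{aperiodic} if it does not contain all $n$ segments of any given length. Let $r_j(a)$ and $r_j^*(a)$ be the numbers of segments in $a$ which start, respectively end, at $j$. The coordinates of $\wt(a)$ are $r_j(a)-r_j^*(a)$.

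\begin{theorem}{\rm \cite{Lus92,LTV99}, see also \cite{JL09}}\label{multiseg}
The crystal $B(-\infty)$ can be identified with the set of aperiodic multisegments in such a way that the following hold.
\begin{enumerate}
\item[{\rm (1)}] List the segments of $a$ which start at $i$ or $i+1$ by decreasing length; for equal lengths, put those starting at $i+1$ first. Write a left bracket for each segment starting at $i+1$, write a right bracket for each segment starting at $i$, and pair the brackets. Then $\varphi_i(a)$ is the number of unpaired right brackets. The operator $e_i$ replaces the segment $(i+1,l)$ of the first unpaired left bracket with $(i,l)$. If there is no such bracket, it adds a segment $(i,i+1)$.
\item[{\rm (2)}] The reflection $(j,l)\mapsto(-l,-j)$ intertwines $e_i^*$ with $e_{-i-1}$.
\end{enumerate}
\end{theorem}

Part (2) reflects the duality for nilpotent representations of the cyclic quiver, which reverses the multiplication in the Hall algebra. In part (1), note that the paired segments are not changed by $e_i$, and remain paired. The next statement is immediate.

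\begin{corollary}\label{rules}
{\rm (1)} We have $\varphi_i(a)\ge r_i(a)-r_{i+1}(a)$. If equality holds, then $e_i$ increases $r^*_{i+1}$ by $1$ and preserves the other $r^*_j$. Otherwise it preserves all $r_j^*$.

{\rm (2)} We have $\varphi^*_i(a)\ge r^*_{i+1}(a)-r^*_{i}(a)$. If equality holds, then $e^*_i$ increases $r_{i}$ by $1$ and preserves the other $r_j$. Otherwise it preserves all $r_j$.
\end{corollary}

Each positive real root is the weight of one segment, and $m\delta$ is the weight of $n$ segments. The $n$ segments of length $m$ have total weight $m\delta$. Therefore
\begin{equation}\label{Gsum}
\sum_{a\in B(-\infty)}t^{\,r_1(a)+\cdots+r_n(a)}\,e^{\wt(a)}=G(t)\,.
\end{equation}

Let $B$ be a finite tensor product of lowest weight crystals. Each component of $B$ has a standard embedding in $B(-\infty)$, and we write $a(c)$ for the image of $c\in B$. We have $\varphi_i(a(c))=\varphi_i(c)$, and $a(e_ic)=e_ia(c)$ whenever $e_ic\ne0$. By decomposing $B(-\theta)\otimes B$ and letting all $\pair{\theta}{i}$ tend to infinity, we see that each component of $B(-\infty)\otimes B$ is isomorphic to $B(-\infty)$, up to a shift of weights. These isomorphisms preserve $\varphi_i$, and send $\emptyset\otimes c$ to $a(c)$.

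\subsection{The modified quantum group}
Let $\widetilde B$ be the crystal of the modified quantized enveloping algebra. We need the following results of Kashiwara.

\begin{theorem}{\rm \cite{Kas94}}\label{peterweyl}
{\rm (1)} The crystal $\widetilde B$ is normal, and $\widetilde B=\bigsqcup_{\lambda\in P}B(\infty)\otimes T_\lambda\otimes B(-\infty)$. It has the involution
\[
(b\otimes t_\lambda\otimes a)^*=b^*\otimes t_{-\lambda-\wt(b)-\wt(a)}\otimes a^*\,.
\]

{\rm (2)} The set of elements of positive level in $\widetilde B$ is in bijection with $\bigsqcup_\omega B(\omega)\times B(\omega)$, where $\omega$ runs over the dominant weights of positive level. The element $u_\infty\otimes t_\omega\otimes\emptyset$ corresponds to $(u_\omega,u_\omega)$. The operators $e_i,f_i$ act on the first component, while $e_i^*,f_i^*$ act as $f_i,e_i$ on the second one.
\end{theorem}

\section{The affine charge}

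In this section we define the charge, state the main theorem, and prove two properties of the statistic. From now on, we fix dominant weights $\Lambda$ and $\mu$ of positive level, with $\Lambda-\mu\in Q^+$.

\subsection{The statistic}

\begin{definition}
For $b\in B(\Lambda)_\mu$ and $j\in I$, let
\[
c_j(b):=\sum_{k\ge0}\varepsilon_{j+k}(s_{j+k-1}\cdots s_{j+1}s_j\,b)=\varepsilon_j(b)+\varepsilon_{j+1}(s_jb)+\varepsilon_{j+2}(s_{j+1}s_jb)+\cdots\,.
\]
The \emph{charge} of $b$ is $\charge(b):=c_1(b)+\cdots+c_n(b)$.
\end{definition}

The sums are finite by Lemma \ref{mean} below. The following theorem is proved in Section \ref{proofs}.

\begin{theorem}\label{main}
We have
\[
K_{\Lambda\mu}(t)=\sum_{b\in B(\Lambda)_\mu}t^{\charge(b)}\,.
\]
\end{theorem}

\begin{example}
Let $n=2$, $\Lambda=\Lambda_0$, and $\mu=\Lambda_0-3\delta$. In the realization of $B(\Lambda_0)$ by partitions with distinct parts, the elements of weight $\mu$ are $(6)$, $(5,1)$, and $(4,2)$. They are fixed by $s_1$, so $c_1=\varepsilon_1+c_0$. All terms of $c_0$ after the second one vanish, and we find the following values.
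\[
\begin{array}{c|c|c|c|c|c}
b&\varepsilon_1(b)&\varepsilon_0(b)&s_0b&\varepsilon_1(s_0b)&\charge(b)\\\hline
(6)&1&0&(7)&0&1\\
(5,1)&0&1&(5,2)&0&2\\
(4,2)&1&0&(4,2,1)&1&3
\end{array}
\]
Hence $K_{\Lambda\mu}(t)=t+t^2+t^3$. This agrees with the product formula of \cite{Vis08}, which gives $\sum_dK_{\Lambda_0,\Lambda_0-d\delta}(t)\,z^d=\prod_{m\ge1}(1-tz^m)^{-1}$ for $n=2$.
\end{example}

\subsection{Two properties of the charge}
We first show that both sides of Theorem \ref{main} have the same derivative at $t=1$.

\begin{lemma}\label{mean}
The roots $\beta_{j,k}:=s_js_{j+1}\cdots s_{j+k-1}(\alpha_{j+k})$, for $j\in I$ and $k\ge 0$, run once through $\Phi^+_{\rm re}$. The charge is finite, and
\[
\sum_{b\in B(\Lambda)_\mu}\charge(b)=\sum_{\alpha\in\Phi^+_{\rm re}}\ \sum_{p\ge1}|B(\Lambda)_{\mu+p\alpha}|=K'_{\Lambda\mu}(1)\,.
\]
\end{lemma}

\begin{proof}
View $j$ as an integer, and $w_k:=s_j\cdots s_{j+k-1}$ as a permutation of $\Z$. It sends $j+k$ to $j$, and it is increasing on the integers not congruent to $j+k$. Put $l_k:=w_k(j+k+1)$, so that $\beta_{j,k}=\xi_j-\xi_{l_k}$. We have $l_k=w_{k+1}(j+k)$ and $l_{k+1}=w_{k+1}(j+k+2)$. Hence $l_0<l_1<\cdots$ is the list of all integers larger than $j$ and not congruent to $j$. This proves the first claim.

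Let $i:=j+k$ and $\mu':=w_k^{-1}\mu$. Then $\pair{\mu'}{i}=\langle\mu,\beta_{j,k}^\vee\rangle\ge0$. So $e_i^p$ is a bijection from the set of $b'\in B(\Lambda)_{\mu'}$ with $\varepsilon_i(b')\ge p$ to $B(\Lambda)_{\mu'+p\alpha_i}$. It follows that
\[
\sum_{b\in B(\Lambda)_\mu}\varepsilon_i(w_k^{-1}b)=\sum_{p\ge1}|B(\Lambda)_{\mu+p\beta_{j,k}}|\,,
\]
which vanishes for large $k$. This gives finiteness and the first equality.

The logarithmic derivative of the second product in $G(t)$ vanishes at $t=1$. Therefore $\Delta\,G'(1)=\sum_{\alpha\in\Phi^+_{\rm re}}\sum_{p\ge1}e^{p\alpha}$, and the second equality follows from \eqref{ct}.
\end{proof}

Next we compare the charge with the numbers of segments.

\begin{lemma}\label{carrier}
Let $j\in\Z$, and let $a_0,a_1,\ldots$ be elements of $B(-\infty)$ with $a_{k+1}=e_{j+k}^{p_k}a_k$ for some $p_k\ge0$. Then $r_j(a_0)\le\sum_{k\ge0}\varphi_{j+k}(a_k)$.
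\end{lemma}

\begin{proof}
Call the segments which start at $i$ the \emph{$i$-segments}. In the bracketing for $e_i$, exactly $r_i(a)-\varphi_i(a)$ of the $(i+1)$-segments are paired, and $e_i$ does not change them. Hence
\[
r_{j+k}(a_k)\le\varphi_{j+k}(a_k)+r_{j+k+1}(a_{k+1})\,.
\]
So it suffices to derive a contradiction from the assumption that, for all large $k$, we have $\varphi_{j+k}(a_k)=0$ and $r_{j+k}(a_k)>0$.

Let $k$ be large, let $i:=j+k$, and let $L_k$ be the largest length of an $i$-segment in $a_k$. Such a segment is paired with an $(i+1)$-segment of length at least $L_k$, which is still present in $a_{k+1}$. Thus $L_{k+1}\ge L_k$. Only the operator $e_{h-1}$ can remove an $h$-segment. So for $0\le h\le n-1$, all $(i+h)$-segments of $a_{k+h}$ are still present in $a_{k+n-1}$. Since $a_{k+n-1}$ is aperiodic, we conclude that $L_{k+n-1}>L_k$.

Let $Y_k$ be the number of $(i+1)$-segments of $a_k$ of length at least $L_k$. The multisegments $a_{k+n-1}$ and $a_{k+1}$ have the same $i$-segments. So $Y_{k+n-1}$ is at most the number of $i$-segments of $a_{k+1}$ which are longer than $L_k$. Each of these was obtained by extending a segment counted by $Y_k$. At least one segment counted by $Y_k$ is paired, and is not extended. Hence $Y_{k+n-1}<Y_k$ for all large $k$, which is impossible.
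\end{proof}

\begin{proposition}\label{bound}
For $b\in B(\Lambda)_\mu$, $j\in I$, and $N\ge1$, we have $r_j\bigl(a(\bb^{\otimes N})\bigr)\le c_j(b)$.
\end{proposition}

\begin{proof}
Let $b_k:=s_{j+k-1}\cdots s_jb$ and $i:=j+k$. By Lemma \ref{mean}, the number $p:=\pair{\wt(b_k)}{i}$ is nonnegative. The tensor product rule gives
\[
\varphi_i(\bb_k^{\otimes N})=\varphi_i(\bb_k)=\varepsilon_i(b_k)\,,\qquad e_i^{Np}(\bb_k^{\otimes N})=(e_i^p\bb_k)^{\otimes N}=\bb_{k+1}^{\otimes N}\,.
\]
Now apply Lemma \ref{carrier} to $a_k:=a(\bb_k^{\otimes N})$.
\end{proof}

\subsection{Main application}\label{applications}
Let $P_\nu$ be the Hall--Littlewood function of a dominant weight $\nu$, as defined in \cite{Vis08}. It is shown there that $\ch B(\Lambda)=\sum_\nu m_{\Lambda\nu}(t)P_\nu$. We have $P_{\nu-\delta}=e^{-\delta}P_\nu$, and Macdonald's constant term identity gives \cite{Mac03}
\[
P_0=\prod_{m\ge1}\frac{1-t^ne^{-m\delta}}{1-te^{-m\delta}}\,.
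\]
By \cite{BKP16}, the spherical Hecke algebra of the $p$-adic loop group of type $A_{n-1}^{(1)}$ has double cosets indexed by dominant weights $\nu$, whose Satake transforms are $P_\nu/P_0$ up to powers of $t$. Here $1/t$ is the cardinality of the residue field.

\begin{corollary}\label{appl}
In the sums below, $\nu$ runs over dominant weights, and $\pi$ runs over partitions; we write $\ell(\pi)$ for the number of parts.
\begin{enumerate}
\item[{\rm (1)}] We have
\[
\ch B(\Lambda)=\sum_{\nu}\ \sum_{b\in B(\Lambda)_\nu}t^{\charge(b)}\,\frac{P_\nu}{P_0}\,.
\]
\item[{\rm (2)}] Lusztig's $t$-analogues for $\widehat{\mathfrak{gl}}_n$ are given by
\[
m^{\mathfrak{gl}}_{\Lambda\mu}(t)=\sum_{\pi}\ \sum_{b\in B(\Lambda)_{\mu+|\pi|\delta}}t^{\charge(b)+n\,\ell(\pi)}\,.
\]
\item[{\rm (3)}] The $t$-string functions of $\widehat{\mathfrak{sl}}_n$ are given by
\[
\sum_{d\in\Z}m_{\Lambda,\mu-d\delta}(t)\,z^d=\prod_{m\ge1}\frac{1-tz^m}{1-t^nz^m}\ \sum_{d\in\Z}\ \sum_{b\in B(\Lambda)_{\mu-d\delta}}t^{\charge(b)}z^d\,.
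\]
\end{enumerate}
\end{corollary}

\begin{proof}
The series which define $m^{\mathfrak{gl}}_{\Lambda\mu}$ and $m_{\Lambda\mu}$ are obtained from $G(t)$ by multiplying it by $\prod_m(1-t^ne^{m\delta})^{-1}$ and by $\prod_m(1-te^{m\delta})/(1-t^ne^{m\delta})$, respectively. So (2) and (3) follow from Theorem \ref{main}. The same comparison gives $\sum_\nu K_{\Lambda\nu}P_\nu=P_0\sum_\nu m_{\Lambda\nu}P_\nu$, which implies (1).
\end{proof}

\begin{remarks}
(1) The formulas in Theorem \ref{main} and in Corollary \ref{appl} (1)--(2) involve no signs, but the product in Corollary \ref{appl} (3) does. We have not absorbed it into the statistic. Thus we do not obtain a cancellation-free formula for the individual polynomials $m_{\Lambda\mu}(t)$. In the other direction, the nonnegativity of $m_{\Lambda\mu}(t)$ proved in \cite{Slo12} does not formally imply that of $K_{\Lambda\mu}(t)$.

(2) If $\alpha_0$ does not occur in $\Lambda-\mu$, then $K_{\Lambda\mu}(t)$ is a classical Kostka--Foulkes polynomial, and only the roots of $\mathfrak{sl}_n$ contribute to the charge. We recover the Lascoux--Sch\"utzenberger theorem in crystal form. By the diagram automorphism $i\mapsto-i$, Theorem \ref{main} also holds for the statistic defined with decreasing indices.

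(3) The charge depends only on the crystal graph. So it can be computed in any model for $B(\Lambda)$, such as multipartitions or the alcove model \cite{LP08}.
\end{remarks}

\section{Demazure crystals and the proof of the main theorem}

In this section we express $K_{\Lambda\mu}(t)$ as a trace in the basis of level one Demazure characters, and we evaluate this trace.

\subsection{Demazure components}
Let $\PP_\lambda:=u_\infty\otimes t_\lambda\otimes B(-\infty)\subset\widetilde B$, and let $\PP$ be the union of the $\PP_\lambda$. We write its elements as pairs $(\lambda,a)$. The weight of such a pair is $\nu:=\lambda+\wt(a)$. The tensor product rule gives
\begin{equation}\label{epsP}
\varepsilon_i(\lambda,a)=\max\bigl(0,\,\varphi_i(a)-\pair{\nu}{i}\bigr)\,,\qquad
\varepsilon^*_i(\lambda,a)=\max\bigl(0,\,\varphi^*_i(a)+\pair{\lambda}{i}\bigr)\,.
\end{equation}
When these numbers are positive, we have $e_i(\lambda,a)=(\lambda,e_ia)$ and $e_i^*(\lambda,a)=(\lambda-\alpha_i,e_i^*a)$, respectively. In particular, $\PP_\lambda$ is an $e$-graph. The same rule shows that if $\varphi_i(a)\ge\pair{\nu}{i}$, then the whole $i$-string of $(\lambda,a)$ lies in $\PP$. Likewise, if $\varphi_i^*(a)\ge-\pair{\lambda}{i}$, then its whole starred $i$-string lies in $\PP$.

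In positive level, we use Theorem \ref{peterweyl} to write $(\lambda,a)$ as a pair $(x,y)\in B(\omega)\times B(\omega)$. Then $\wt(x)=\nu$, $\wt(y)=\lambda$, and $\varphi_i(y)=\varepsilon_i^*(\lambda,a)$. For $y\in B(\omega)$, let
\[
D_y:=\{x\in B(\omega)\,:\,(x,y)\in\PP\}\,.
\]

\begin{proposition}\label{components}
Let $y_0,\ldots,y_L$ be an $i$-string in $B(\omega)$, with $y_h=f_i^hy_0$. Then $D_{y_h}=D_{y_0}$ for $h<L$, and $D_{y_L}=F_iD_{y_h}$ for $h\le L$. Every $D_y$ is a Demazure crystal, and $D_{u_\gamma}=D(\gamma)$. Hence the components of $\PP$ of positive level are the Demazure crystals $D_y\times\{y\}$.
\end{proposition}

\begin{proof}
Let $x_0,\ldots,x_{L'}$ be another $i$-string, and let $S$ be the set of pairs $(x_g,y_h)$ which lie in $\PP$. This set is stable under decreasing $g$ and increasing $h$. So if it is nonempty, it contains $(\lambda,a):=(x_0,y_L)$. For this element, \eqref{epsP} gives
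\[
\varphi_i(a)\le\pair{\nu}{i}\,,\qquad\varphi_i^*(a)\le-\pair{\lambda}{i}\,.
\]
By Corollary \ref{rules}, we have $\varphi_i(a)+\varphi_i^*(a)\ge\pair{\nu-\lambda}{i}$. So both inequalities are equalities, and $S$ contains all pairs with $g=0$ or $h=L$.

Suppose that $S$ also contains a pair with $g>0$ and $h<L$. By the remarks after \eqref{epsP}, it contains all pairs with this value of $h$, and then all pairs. Thus $S$ is empty, or the whole rectangle, or the set defined by ``$g=0$ or $h=L$''. This proves the first statement.

If $y=u_\omega$, then $\wt(x)=\omega+\wt(a)$ forces $a=\emptyset$, so $D_{u_\omega}=\{u_\omega\}$. The other statements follow from \eqref{demazure}, by induction on the height of $\omega-\wt(y)$.
\end{proof}

\begin{corollary}\label{tensorD}
Let $\theta$ be a dominant weight, and let $B$ be a finite tensor product of lowest weight crystals.
\begin{enumerate}
\item[{\rm (1)}] If $u_\theta\otimes D(\gamma)\otimes B$ has positive level, then its components are Demazure crystals.
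\item[{\rm (2)}] For $c\in B$, the component of $u_\theta\otimes c$ in $u_\theta\otimes B$ is isomorphic to the component of $(\lambda,a(c))$ in $\PP$, where $\lambda+\wt(a(c))=\theta+\wt(c)$.
\end{enumerate}
\end{corollary}

\begin{proof}
For an element $v=u_\theta\otimes(\lambda,a)\otimes c$, we have $\varepsilon_i(v)=\max\bigl(0,\,\varphi_i(a\otimes c)-\pair{\wt(v)}{i}\bigr)$. When this is positive, $e_i$ acts on $a\otimes c$. Recall that $B(-\infty)\otimes B$ is a disjoint union of shifted copies of $B(-\infty)$. By \eqref{epsP}, it follows that $u_\theta\otimes\PP_\lambda\otimes B$ is a disjoint union of $e$-graphs $\PP_{\lambda'}$. Now (1) holds because $D(\gamma)$ is a component of $\PP_\gamma$. For (2), note that $u_\theta$ is isomorphic to the component $\{(\theta,\emptyset)\}$ of $\PP_\theta$.
\end{proof}

\subsection{Polynomial Demazure crystals}
We call a weight of level one \emph{polynomial} if all its coordinates are nonnegative. A level one Demazure crystal is \emph{polynomial} if all its weights are. For $(\lambda,a)\in\PP$ of weight $\nu$, let
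\[
m_j(\lambda,a):=\nu_j-r_j(a)=\lambda_j-r_j^*(a)\qquad(j\in I)\,.
\]

\begin{proposition}\label{criterion}
Let $(\lambda,a)\in\PP$ have level one, and let its component be isomorphic to $D(\gamma)$. Then $\min_jm_j(\lambda,a)=\min_j\gamma_j$. Consequently, the following are equivalent: $\gamma$ is polynomial; $D(\gamma)$ is polynomial; $\nu_j\ge r_j(a)$ for all $j$.
\end{proposition}

\begin{proof}
We first show that $\min_jm_j$ is constant on components. Suppose that $e_i(\lambda,a)\ne0$. By Corollary \ref{rules} (1), the operator $e_i$ preserves all $m_j$, unless $\varphi_i(a)=r_i(a)-r_{i+1}(a)$. In that case it only lowers $m_{i+1}$ by $1$. But then \eqref{epsP} gives $r_i(a)-r_{i+1}(a)>\nu_i-\nu_{i+1}$, that is, $m_{i+1}>m_i$. So the minimum does not change.

For $y\in B(\omega)$, with $\omega$ of level one, let $m(y)$ be the vector $(m_j)$ of the element $(u_\omega,y)$ of $\PP$. Put
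\[
g_i(y):=m_i(y)-m_{i+1}(y)+\delta_{i,0}\,.
\]
These integers have sum $1$. By Corollary \ref{rules} (2) and \eqref{epsP}, we have $\varphi_i(y)\ge g_i(y)$. Moreover, when $\varphi_i(y)>0$, passing from $y$ to $f_iy$ lowers $m_i$ by $1$ if $\varphi_i(y)=g_i(y)$, and makes no other change in $m(y)$.

We claim that all $g_i(y)$ are nonnegative, so that one of them is $1$ and the others are $0$. This holds for $y=u_\omega$, where $g_i=\pair{\omega}{i}$. It is preserved by $f_i$, because a change occurs only if $g_i(y)=\varphi_i(y)=1$, and then $g_i(f_iy)=0$ and $g_{i-1}(f_iy)=1$.

It follows that, along an $i$-string $y_0,\ldots,y_L$, we have $m(y_h)=m(y_0)$ for $h<L$. Also, for any $h\le L$, the vector $m(y_L)$ is obtained from $m(y_h)$ by subtracting $g_i(y_h)$ from the entry $m_i$. In particular, $m(y_L)$ is determined by $i$ and $m(y_h)$.

We now show by induction that, for every $y$, there is an extremal element $y'$ with $D_{y'}=D_y$ and $m(y')=m(y)$. If $y\ne u_\omega$, write $y=y_h$ with $h>0$ in some $i$-string. If $h<L$, we take $y':=y_0'$. If $h=L$, we take for $y'$ the last element of the $i$-string of $y_0'$. Both choices work by Proposition \ref{components} and the previous paragraph.

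Finally, let $(\lambda,a)=(x,y)$. Then $y'=u_\gamma$. The element $(u_\gamma,u_\gamma)$ lies in $\PP$, and its multisegment has weight $0$, so it is $(\gamma,\emptyset)$. Hence
\[
\min_jm_j(\lambda,a)=\min_jm_j(y)=\min_jm_j(y')=\min_jm_j(\gamma,\emptyset)=\min_j\gamma_j\,.
\]
The last statement follows, since $\nu_j\ge m_j$ for every element of the component.
\end{proof}

\subsection{A trace formula}
Let $J:=\{i\in I\,:\,\pair{\mu}{i}=0\}$. This is a proper subset of $I$. Both sides of Theorem \ref{main} are invariant under rotations of the Dynkin diagram, so we assume from now on that $0\notin J$. The subgroup $W_J$ generated by the $s_j$, $j\in J$, is then a Young subgroup $S_{n_1}\times\cdots\times S_{n_p}$ of $S_n$. Its Poincar\'e polynomial is
\begin{equation}\label{poincare}
W_J(t)=\frac{1}{(1-t)^n}\prod_{h=1}^p(1-t)(1-t^2)\cdots(1-t^{n_h})\,.
\end{equation}
We say that an $e$-graph is \emph{$J$-stable} if it is stable under $f_j$ for all $j\in J$. This depends only on its isomorphism class. The Demazure crystal $D(\gamma)$ is $J$-stable if and only if $\pair{\gamma}{j}\le0$ for all $j\in J$.

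\begin{definition}
A \emph{loop} is a pair $(D,C)$, where $D=D(\gamma)$ is a $J$-stable Demazure crystal of level one, and $C$ is a component of $u_\mu\otimes D\otimes B(-\Lambda)$ which is isomorphic to $D$. Its \emph{degree} is $|\gamma|$, and it is \emph{polynomial} if $D$ is. We identify loops which differ by a shift of all weights by a multiple of $\delta$.
\end{definition}

\begin{proposition}\label{trace}
We have
\[
\frac{K_{\Lambda\mu}(t)}{(1-t)^n}=W_J(t)\sum_{(D,C)}t^{\deg(D,C)}\,,
\]
where the sum is over all polynomial loops.
\end{proposition}

\begin{proof}
Consider the formal sums of exponentials of level one weights which are supported in a finite union of sets $\lambda+Q^+$. By unitriangularity, such a sum can be expanded uniquely in each of the three families $e^\lambda$, $\kappa_\lambda$, and $e^\lambda/\Delta=\ch\PP_\lambda$. Let $\pr$ be the projection which keeps the terms $\kappa_\gamma$ with $\gamma$ polynomial, and removes the others. By Proposition \ref{criterion}, its image consists of the sums supported on polynomial weights.

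Put $x_j:=e^{\xi_j}$. We work with sums in which only finitely many degrees occur. The image of $\pr$ is then $R:=e^{\Lambda_0}\,\Z((e^\delta))[x_1,\ldots,x_n]$, graded by the degree.

Propositions \ref{components} and \ref{criterion} show that $\pr(e^\lambda/\Delta)$ is the sum of $e^{\lambda+\wt(a)}$ over all $a$ such that $\lambda_j+\wt(a)_j\ge r_j(a)$ for all $j$. Therefore
\begin{equation}\label{prformula}
[e^\nu]\,\pr(g)=\sum_{a\,:\ r_j(a)\le\nu_j\ \forall j}[e^{\nu-\wt(a)}]\,(\Delta g)\,.
\end{equation}
Moreover, $\pr(e^\lambda/\Delta)$ has lowest term $e^\lambda$ if $\lambda$ is polynomial, and is zero otherwise. Hence
\begin{equation}\label{kernel}
\pr(g)=0\quad\Longleftrightarrow\quad[e^\lambda]\,(\Delta g)=0\ \text{ for all polynomial }\lambda\,.
\end{equation}

Define a $\Z((e^\delta))$-linear operator $T$ on $R$ by $T(g):=\pr(Fg)$, with $F$ as in \eqref{ct}. It preserves the degree. For a $T$-stable graded free submodule $R'$, let $\tr(R')\in\Z[[t]]$ be the coefficient of $e^0$ in the graded trace of $T$ on $R'$. We compute in the monomial basis, using \eqref{prformula}, \eqref{Gsum}, and \eqref{ct}:
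\[
\tr(R)=\sum_{\nu\in\Z_{\ge0}^n}t^{|\nu|}\sum_{a\,:\ r_j(a)\le\nu_j\ \forall j}[e^0]\,\bigl(F\Delta\,e^{\wt(a)}\bigr)=\frac{[e^0]\,(F\Delta\,G(t))}{(1-t)^n}=\frac{K_{\Lambda\mu}(t)}{(1-t)^n}\,.
\]

We claim that $T$ commutes with the divided differences $\partial_j:=(x_j-x_{j+1})^{-1}(1-s_j)$, for $j\in J$. Let $g\in R$ and $h:=Fg-T(g)$. The sum $h$ has finitely many terms for each power of $e^\delta$, and $\pr(h)=0$. Since $F$ is $s_j$-invariant, it suffices to show that $\pr(\partial_jh)=0$. Write $\Delta=(1-e^{\alpha_j})\Delta'$, where $\Delta'$ is $s_j$-invariant, and put $v:=\Delta'h$. By \eqref{kernel}, we have $[e^\lambda]\,v=[e^{\lambda-\alpha_j}]\,v$ for all polynomial $\lambda$. So the coefficients of $v$ are constant on the polynomial weights in each coset of $\Z\alpha_j$, and $v-s_jv$ has no polynomial terms. The same is then true of
\[
\Delta\,\partial_jh=-x_{j+1}^{-1}(v-s_jv)\,.
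\]
The claim follows from \eqref{kernel}.

Let $R^J$ be the module of $W_J$-invariants. Let $R_k$ be the common kernel of the operators $\partial_w$ with $w\in W_J$ and $\ell(w)>k$. The operators $\partial_w$ with $\ell(w)=k$ lower the degree by $k$ and commute with $T$. They give an isomorphism from $R_k/R_{k-1}$ to a direct sum of copies of $R^J$; surjectivity is seen by multiplying invariants by Schubert polynomials. Hence $\tr(R)=W_J(t)\,\tr(R^J)$.

The Demazure operator of the longest element of $W_J$ projects $R$ onto $R^J$. So, by \eqref{demazure}, the characters of the polynomial $J$-stable Demazure crystals, taken up to $\delta$-shifts, form a basis of $R^J$. The product $F\kappa_\gamma$ is the character of $u_\mu\otimes D(\gamma)\otimes B(-\Lambda)$. By Corollary \ref{tensorD} (1), computing $\tr(R^J)$ in this basis amounts to counting the polynomial loops.
\end{proof}

\subsection{Fixed points}
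We say that $x$ is \emph{$J$-highest} if $\varepsilon_j(x)=0$ for all $j\in J$. A \emph{$J$-component} is a component with respect to the arrows colored by $J$. For $\theta$ dominant, let $B_J(\theta)$ be the $J$-component of $u_\theta$ in $B(\theta)$. It is an $e$-graph on which $\varepsilon_i=0$ for $i\notin J$. The following observation will be used twice.

\begin{lemma}\label{screening}
Let $D$ be a $J$-stable Demazure crystal, and let $N\ge\varepsilon_i(x)$ for all $x\in D$ and $i\in I$. Then the components of $u_{N\mu}\otimes D$ are given by the $J$-components of $D$. The one with $J$-highest element $x$ is isomorphic to $B_J(\wt(x)+N\mu)$.
\end{lemma}

\begin{proof}
By \eqref{tensor}, the operator $e_i$ vanishes on $u_{N\mu}\otimes D$ if $i\notin J$, and acts on the second factor if $i\in J$.
\end{proof}

Call a pair $(b,\nu)$ \emph{admissible} if $b\in B(\Lambda)_\mu$, and $\nu$ is a weight of level one, taken modulo $\delta$, such that
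\begin{equation}\label{adm}
\nu_j-\nu_{j+1}\ge\varepsilon_j(b)\qquad\text{for all }j\in J\,.
\end{equation}

\begin{theorem}\label{fixed}
There is a bijection between loops and admissible pairs $(b,\nu)$. The loop which corresponds to $(b,\nu)$ has degree $|\nu|$. For all sufficiently large $N$, depending on $(b,\nu)$, this loop is polynomial if and only if
\[
\nu_j\ge r_j\bigl(a(\bb^{\otimes N})\bigr)\qquad\text{for all }j\in I\,.
\]
\end{theorem}

\begin{proof}
A \emph{state} of weight $\nu$ is the isomorphism class of a pair $\sigma=(D,x)$, where $D$ is a $J$-stable Demazure crystal of level one, and $x\in D$ is a $J$-highest element of weight $\nu$. Let $b\in B(\Lambda)_\mu$. For $j\in J$ we have $\varepsilon_j(\bb)=\varepsilon_j(b)$. So $u_\mu\otimes x\otimes\bb$ is $J$-highest if and only if \eqref{adm} holds. In this case, let $\sigma\cdot b$ be the pair formed by this element and its component in $u_\mu\otimes D\otimes B(-\Lambda)$. The latter $e$-graph is $J$-stable. So, by Corollary \ref{tensorD} (1), $\sigma\cdot b$ is again a state of weight $\nu$. We show that both sets in the theorem are in bijection with the pairs $(\sigma,b)$ such that $\sigma\cdot b=\sigma$, up to $\delta$-shifts.

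\emph{Step 1: each admissible pair $(b,\nu)$ has a unique fixed state.} Apply $b$ to $\sigma=(D,x)$ a total of $N$ times. The result $\sigma\cdot b^N$ is given by $u_{N\mu}\otimes x\otimes\bb^{\otimes N}$ and its component in $u_{N\mu}\otimes D\otimes B(-\Lambda)^{\otimes N}$. By Lemma \ref{screening}, for large $N$ it is the pair $\sigma_N$ formed by
\begin{equation}\label{sigmaN}
u_{\nu+N\mu}\otimes\bb^{\otimes N}\quad\text{and its component in}\quad B_J(\nu+N\mu)\otimes B(-\Lambda)^{\otimes N}\,.
\end{equation}
This pair does not depend on $\sigma$, so there is at most one fixed state of weight $\nu$. States of weight $\nu$ exist: take $x=u_\nu$ in $D(\gamma)$, where $\gamma\in W_J\nu$ is $J$-antidominant. For any such state $\sigma$ and large $N$, we have $\sigma\cdot b^N=\sigma_N=(\sigma\cdot b)\cdot b^N$. Hence $\sigma\cdot b^N$ is fixed.

\emph{Step 2: each loop has a unique fixed point.} Let $(D,C)$ be a loop, and let $\iota:D\to C$ be the unique isomorphism. Let $p(x)\in D$ be the middle factor of $\iota(x)$. If $x$ is $J$-highest, then so is $p(x)$, by \eqref{tensor}. Iterating $\iota$ gives a map
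\[
D\longrightarrow u_{N\mu}\otimes D\otimes B(-\Lambda)^{\otimes N}
\]
which commutes with all $e_i$, and whose middle factor is $p^N$. Since $D$ is connected, Lemma \ref{screening} shows that $p^N(D)$ lies in a single $J$-component when $N$ is large. So $p^N$ is constant on the $J$-highest elements. Therefore $p$ has exactly one $J$-highest fixed point $x$.

Write $\iota(x)=u_\mu\otimes x\otimes\bb$. Comparing weights gives $\wt(b)=\mu$, and we have $(D,x)\cdot b=(D,x)$. Conversely, if $(D,x)\cdot b=(D,x)$, then the component $C$ of $u_\mu\otimes x\otimes\bb$ defines a loop with fixed point $x$. These two constructions are inverse to each other. Together with Step 1, they give the bijection. All weights of $D$ have the same degree, which is $|\nu|$.

\emph{Step 3: polynomiality.} Let $N$ be large, and put $\theta:=\nu+N\mu$. Identify $D$ with the component in \eqref{sigmaN}, and let $D'$ be its intersection with $u_\theta\otimes B(-\Lambda)^{\otimes N}$. Then $D'$ is stable under all $e_i$, and each of its elements can be raised to the highest element of $D$. So $D'$ is the component of $u_\theta\otimes\bb^{\otimes N}$ in $u_\theta\otimes B(-\Lambda)^{\otimes N}$.

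By \eqref{tensor}, $D'$ contains all $J$-highest elements of $D$. Hence every weight of $D$ lies in the convex hull of the $W_J$-orbit of a weight of $D'$. Since $W_J$ permutes the coordinates, $D$ is polynomial if and only if $D'$ is. It remains to apply Corollary \ref{tensorD} (2) and Proposition \ref{criterion} to $D'$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{proofs}
Fix $b\in B(\Lambda)_\mu$. By Proposition \ref{bound}, the numbers $r_j(a(\bb^{\otimes N}))$ are bounded. So there are integers $d_j\le c_j(b)$, for $j\in I$, and infinitely many $N$ such that $r_j(a(\bb^{\otimes N}))=d_j$ for all $j$. By Theorem \ref{fixed}, the polynomial loops associated with $b$ correspond to the vectors $\nu\in\Z^n$ which satisfy \eqref{adm} and $\nu_j\ge d_j$ for all $j$.

For $j\in J$, we have $\varphi_j(\bb^{\otimes N})=\varepsilon_j(b)$. So Corollary \ref{rules} (1) gives $d_j\le\varepsilon_j(b)+d_{j+1}$, and the condition $\nu_j\ge d_j$ follows from \eqref{adm} and $\nu_{j+1}\ge d_{j+1}$. Recall that $0\notin J$. By descending induction on $j=n,\ldots,1$, the conditions on $\nu$ reduce to
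\[
\nu_j\ge d_j\quad(j\notin J)\,,\qquad\nu_j\ge\varepsilon_j(b)+\nu_{j+1}\quad(j\in J)\,.
\]
Let $(c_j'(b))$ be the solution in which all these inequalities are equalities, and put $c'(b):=\sum_jc'_j(b)$. The other solutions are obtained from it by adding a partition with at most $n_h$ parts to the $h$th block of coordinates, for each $h$. By \eqref{poincare}, we obtain
\[
W_J(t)\sum_\nu t^{|\nu|}=\frac{t^{c'(b)}}{(1-t)^n}\,.
\]
Summing over $b$ and using Proposition \ref{trace}, we conclude that
\begin{equation}\label{almost}
K_{\Lambda\mu}(t)=\sum_{b\in B(\Lambda)_\mu}t^{c'(b)}\,.
\end{equation}

For $j\in J$ we have $s_jb=b$, so $c_j(b)=\varepsilon_j(b)+c_{j+1}(b)$. For $j\notin J$ we have $c_j'(b)=d_j\le c_j(b)$. It follows that $c_j'(b)\le c_j(b)$ for all $j$, and thus $c'(b)\le\charge(b)$. On the other hand, \eqref{almost} and Lemma \ref{mean} give
\[
\sum_{b\in B(\Lambda)_\mu}c'(b)=K_{\Lambda\mu}'(1)=\sum_{b\in B(\Lambda)_\mu}\charge(b)\,.
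\]
Therefore $c'(b)=\charge(b)$ for every $b$, and \eqref{almost} is the desired formula. \qed

\end{document}
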